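\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem*{theorem*}{Theorem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Sy}{\mathfrak{S}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\ct}{\operatorname{ct}}

\title[Higher parallelogram identities]{Higher parallelogram identities on groups
and the Nagata--Higman index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $n$ and every finitely generated group $\Gamma$, we describe the
Zariski-tangent space at the trivial character of the character varieties of
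$\Gamma$ in $\GL_n(\C)$ and $\SL_n(\C)$. The case of $\SL_2(\C)$ is a theorem of
March\'e and Wolff on the parallelogram identity.

The tangent vectors are polynomial functions on $\Gamma$, and their largest
possible order is the Nagata--Higman index $d(n)$. We prove that
$d(n)<0.71\,n^2+n$. The previous bounds were $n^2$, due to Razmyslov, and $n^2-2$,
due to Goel. We also show that for $n\geqslant3$ the trivial character is a smooth
point if and only if $\dim H_1(\Gamma,\C)\leqslant1$.
\end{abstract}
\maketitle

\section{Introduction}

On $\Z^r$, the only complex solutions of the parallelogram identity
\[ f(xy)+f(xy^{-1})=2f(x)+2f(y) \]
are the quadratic forms. On an arbitrary finitely generated group $\Gamma$, the
solutions are the tangent vectors to the $\SL_2(\C)$-character variety at the
trivial character, as Chenevier observed \cite{Chenevier}. March\'e and Wolff
\cite[Theorem~1.1]{MW} determined all of them. Set $H=H_1(\Gamma,\C)$ and let
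$c\colon H_2(\Gamma,\C)\to\Lambda^2H$ be dual to the cup product. Their theorem
says that the solutions are polynomial of order at most $3$, and that modulo
quadratic forms they are the linear forms on $\Lambda^3H$ which vanish on
$H\wedge c(H_2(\Gamma,\C))$.

They also wrote down the corresponding equation for $\GL_n(\C)$ and suggested
extending their results. We do this here for all $n$. The main difficulty is to
find what replaces the number $3$. Throughout, $n\geqslant2$ and $\Gamma$ is
finitely generated.

\subsection{Description of the higher parallelogram functions}

We extend functions on $\Gamma$ linearly to $\C[\Gamma]$ and denote by $I$ the
augmentation ideal. A function is \emph{polynomial of order $\leqslant m$} if it
vanishes on $I^{m+1}$. We write
$\varepsilon_m(\gamma_1,\ldots,\gamma_m)=(\gamma_1-1)\cdots(\gamma_m-1)$.
Let $\PP_n(\Gamma)$ be the space of conjugation invariant functions
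$f\colon\Gamma\to\C$ such that $f(1)=0$ and
\begin{equation}\label{eq:higher}
  \sum_{\pi\in\Sy_n}f\circ\varepsilon_{n+1}
  (\gamma_0,\gamma_{\pi(1)},\ldots,\gamma_{\pi(n)})=0
  \qquad\text{for all }\gamma_0,\ldots,\gamma_n\in\Gamma.
\end{equation}
This is the tangent space in rank $n$ (Observation~\ref{obs:tangent}).

The \emph{Nagata--Higman index} $d(n)$ is the least $m$ such that
$x_1\cdots x_m=0$ holds in every non-unital associative algebra of characteristic
zero satisfying the identity $x^n=0$. It does not depend on the ground field.
Let us introduce the constant
\begin{equation}\label{eq:alpha}
  \alpha=\exp\left(-\int_0^1\Bigl(\frac1u-\frac{2}{u-\log(1-u)}\Bigr)du\right)
  \approx0.703 .
\end{equation}

\begin{theorem}\label{theo:order}
  Every element of $\PP_n(\Gamma)$ is polynomial of order $\leqslant d(n)$, and
  this order is attained on a free group. For all $n\geqslant3$,
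  \[ d(n)\leqslant\frac{4n^2-2}{5}\qquad\text{and}\qquad
     d(n)\leqslant\alpha\,(n+0.53)^2<0.71\,n^2+n. \]
\end{theorem}

The substance of the theorem lies in the two inequalities. Razmyslov
\cite{Razmyslov} proved $d(n)\leqslant n^2$ in 1974. Kuzmin \cite{Kuzmin} proved
$d(n)\geqslant n(n+1)/2$ and conjectured equality, which is known for
$n\leqslant4$ (see \cite{Higman,VaughanLee}). To our knowledge, the only
improvement of Razmyslov's bound for general $n$ is the recent inequality
$d(n)\leqslant n^2-2$ of Goel \cite{Goel}. Theorem~\ref{theo:order} lowers the
leading coefficient, and it improves the known bound for every $n\geqslant5$. For
instance it gives $d(5)\leqslant19$ and $d(6)\leqslant28$, where the bounds recorded
in \cite{Goel} are $21$ and $34$. It also recovers the sharp bound
$d(3)\leqslant6$.

By \cite{Procesi,Razmyslov}, the invariants of any number of $n\times n$ matrices
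under simultaneous conjugation are generated in degree $\leqslant d(n)$. They are
therefore generated in degree less than $0.71\,n^2+n$.

We can now describe $\PP_n(\Gamma)$. An \emph{$n$-trace} on a non-unital
$\C$-algebra is a linear form $\Phi$ such that $\Phi(xy)=\Phi(yx)$ and
$\Phi(x^{n+1})=0$ for all $x,y$. Let $T(H)$ be the tensor algebra of $H$, and let
$\mathcal E_n(H)$ be the space of $n$-traces on
$T_+(H)=\bigoplus_{m\geqslant1}H^{\otimes m}$. Its elements vanish in degrees
$>d(n)$ (Lemma~\ref{lem:nil}). Hence it is finite-dimensional, it depends only on
$n$ and $H$, and its elements may be evaluated on formal series.

\begin{theorem}\label{theo:description}
  There is a linear map
  $\kappa\colon H_2(\Gamma,\C)\to\prod_{k\geqslant2}H^{\otimes k}$, taking values
  in Lie series and with quadratic part $c$, such that for every $n$,
  \[ \PP_n(\Gamma)\simeq\bigl\{\Phi\in\mathcal E_n(H)\ \big|\
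     \Phi(\kappa(y)w)=0\text{ for all }y\in H_2(\Gamma,\C),\ w\in T(H)\bigr\}. \]
  If $f$ has order $\leqslant m$, the corresponding form $\Phi$ vanishes in degrees
  $>m$ and its part of degree $m$ is $f\circ\varepsilon_m$. The vectors tangent to
  the $\SL_n(\C)$-character variety are those for which $\Phi$ vanishes on $H$.
\end{theorem}

The map $\kappa$ is computed from a presentation of $\Gamma$, and only its terms of
degree $<d(n)$ matter. For $n=2$ only $c$ remains, and we recover the theorem of
March\'e and Wolff. For $n=3$ the cup product is no longer enough; see
Section~\ref{ssec:examples}.

\subsection{Relation with the character variety}

For $G=\GL_n(\C)$ or $\SL_n(\C)$, we write $X(\Gamma,G)$ for the affine scheme
$\Hom(\Gamma,G)/\!/G$, which need not be reduced. We use Procesi's theorem
\cite{Procesi} in the form given by Chenevier \cite[Chap.~2]{ChenevierHab}; see
also \cite[Section~1.2]{MW}.

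\begin{theorem*}[Procesi]
  Let $R$ be a commutative $\C$-algebra. Taking traces identifies the $R$-points of
  $X(\Gamma,\GL_n(\C))$ with the conjugation invariant maps
  $\chi\colon\Gamma\to R$ such that $\chi(1)=n$ and
  \begin{equation}\label{eq:Frobenius}
    \sum_{\sigma\in\Sy_{n+1}}\operatorname{sgn}(\sigma)
    \prod_{(i_1\ldots i_k)\text{ cycle of }\sigma}
    \chi(\gamma_{i_1}\cdots\gamma_{i_k})=0
    \quad\text{for all }\gamma_0,\ldots,\gamma_n\in\Gamma.
  \end{equation}
\end{theorem*}

The following is another form of the equation derived in \cite[Section~1.2]{MW}.

\begin{observation}\label{obs:tangent}
  The Zariski-tangent space of $X(\Gamma,\GL_n(\C))$ at the trivial character is
  $\PP_n(\Gamma)$. Restriction to $I$ identifies it with the space of $n$-traces on
  $I$.
\end{observation}
\begin{proof}
  Put $\chi=n+\epsilon f$ with $\epsilon^2=0$. By multilinearity, it is enough to
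  test \eqref{eq:Frobenius} on elements of $I\cup\{1\}$. If one argument is $1$,
  the sum is divisible by $\chi(1)-n=0$. On $I$ we have $\chi=\epsilon f$, so if
  all arguments lie in $I$, only the $(n+1)$-cycles contribute. This gives
  \eqref{eq:higher}, which is the polarization of the identity $f(x^{n+1})=0$
  on~$I$.
\end{proof}

March\'e and Wolff showed that in $\SL_2(\C)$, only quadratic forms of rank
$\leqslant2$ can be tangent to deformations of the trivial character. Here is the
analogue in rank $n$.

\begin{theorem}\label{theo:obstruction}
  Let $\chi=n+tf+\cdots$ be a $\C[[t]]$-point of $X(\Gamma,\GL_n(\C))$. Then $f$
  has order $\leqslant n$, and there are $\ell_i\in\Hom(\Gamma,\C)$, indexed by
  $i\in\Z/n\Z$, with the following properties.
  \begin{enumerate}
  \item $f\circ\varepsilon_n(\gamma_1,\ldots,\gamma_n)=
    \sum_i\ell_{i+1}(\gamma_1)\ell_{i+2}(\gamma_2)\cdots\ell_{i+n}(\gamma_n)$.
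  \item If $\ell_i(\gamma)=0$ for all $i$, then $f((\gamma-1)^j)=0$ for all $j>n/2$.
  \end{enumerate}
\end{theorem}

In $\SL_2(\C)$, the case $\dim H=2$ is delicate, and \cite{MW} gives several
sufficient conditions for smoothness. In higher rank the answer depends only on
$\dim H$.

\begin{theorem}\label{theo:smooth}
  Let $n\geqslant3$ and $G=\GL_n(\C)$ or $\SL_n(\C)$. The trivial character is a
  smooth point of $X(\Gamma,G)$ if and only if $\dim H_1(\Gamma,\C)\leqslant1$.
\end{theorem}

\subsection{Further remarks}

{\bf 1.} The optimal form of Theorem~\ref{theo:order} would be Kuzmin's conjecture
$d(n)=n(n+1)/2$, which we neither prove nor disprove. The range left open for the
leading coefficient is now $[1/2,\alpha]$ instead of $[1/2,1]$.

{\bf 2.} The link between nil algebras and traces, and the reduction to linear
combinations of long cycles (Section~\ref{ssec:cycles}), are due to Razmyslov,
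Procesi and Formanek \cite{Razmyslov,Procesi,Formanek}. The same reduction is the
starting point of \cite{Goel}, where the two largest degrees are excluded by means
of the branching rule, Jucys--Murphy elements and characters of the alternating
group. Our new ingredient is the monotonicity statement of
Proposition~\ref{prop:monotone}, which uses the absence of short cycles of
\emph{every} length. We combine it with Kerov's formula for the cotransition
measure \cite{Kerov}.

{\bf 3.} Theorem~\ref{theo:description} rests on the minimal presentation of the
completed group algebra, which is classical (see for instance \cite{SuciuWang});
we include the short argument. At sums of pairwise distinct irreducible characters,
tangent spaces were described by Wang-Erickson \cite{WangErickson}, refining work
of Bella\"iche. The trivial character is at the opposite extreme.

{\bf 4.} Theorem~\ref{theo:order} gives information at every character. A tangent
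vector at the character of $\rho$ restricts to an $n$-trace on the kernel
$\mathfrak k$ of $\rho\colon\C[\Gamma]\to M_n(\C)$, by the proof of
Observation~\ref{obs:tangent}. It therefore vanishes on $\mathfrak k^{d(n)+1}$.

\section{Solving the higher parallelogram identity}

\subsection{Traces, nil algebras and long cycles}\label{ssec:cycles}

\begin{lemma}\label{lem:nil}
  Every $n$-trace on an algebra $N$ vanishes on $N^{d(n)+1}$. On the free
  non-unital algebra on $x_1,\ldots,x_m$ with $m=d(n)$, there is a homogeneous
  $n$-trace $f$ such that $f(x_1\cdots x_m)\neq0$.
\end{lemma}
\begin{proof}
  Polarization gives $f(x^ny)=0$ for all $x,y\in N$. By cyclicity $f$ vanishes on
  $\mathfrak nN$, where $\mathfrak n$ is the ideal generated by the $n$-th powers.
  As $N^{d(n)}\subset\mathfrak n$, the first assertion follows.

  By the definition of $m$, there is a linear form $\phi$ on the free algebra which
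  kills $\mathfrak n$ and not $x_1\cdots x_{m-1}$. Put $f(ux_mv)=\phi(vu)$ if
  the word $ux_mv$ contains each letter exactly once, and $f=0$ on all other words.
  Then $f$ is cyclic. If $u_0=ux_mv,u_1,\ldots,u_n$ are nonempty words which together
  contain each letter once, then
  \[ \sum_{\pi\in\Sy_n}f(u_0u_{\pi(1)}\cdots u_{\pi(n)})
     =\phi\Bigl(v\sum_{\pi\in\Sy_n}u_{\pi(1)}\cdots u_{\pi(n)}\,u\Bigr)=0. \]
  Hence $f$ is an $n$-trace.
\end{proof}

For finite sets $A,B$ of the same cardinality, let $M(A,B)$ be the Hermitian space
with the bijections $A\to B$ as an orthonormal basis. The group $\Sy_B$ acts on it on
the left and $\Sy_A$ on the right. There is an orthogonal decomposition
\[ M(A,B)=\bigoplus_{\lambda\vdash|A|}M_\lambda, \]
where $M_\lambda$ is the isotypic component of the irreducible module $S^\lambda$
for both actions. We write $\psi=\sum\psi_\lambda$ accordingly. We call a Young
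diagram \emph{small} if it has at most $n$ rows and at most $n$ columns, and we
call $\psi$ \emph{small} if $\psi_\lambda=0$ whenever $\lambda$ is not small.

\begin{lemma}\label{lem:box}
  Let $m=d(n)$ and $X=\{1,\ldots,m\}$. There is a nonzero small element
  $\psi\in M(X,X)=\C[\Sy_m]$ supported on the $m$-cycles.
\end{lemma}
\begin{proof}
  Take $f$ as in Lemma~\ref{lem:nil}. Set
  $\psi(\sigma)=f(x_1x_{\sigma(1)}\cdots x_{\sigma^{m-1}(1)})$ if $\sigma$ is an
  $m$-cycle, and $\psi(\sigma)=0$ otherwise.

  Let $S\subset X$ have $n+1$ elements and let $\tau\in\Sy_m$. The permutations
  $\tau\pi$ with $\pi\in\Sy_S$ are those which agree with $\tau$ outside $S$. The
  arrows $i\to\tau(i)$ for $i\notin S$ divide $X$ into $n+1$ paths and possibly some
  cycles. If there is a cycle, no $\tau\pi$ is an $m$-cycle. Otherwise, let
  $u_0,\ldots,u_n$ be the words read along the paths. Then
  \[ \sum_{\pi\in\Sy_S}\psi(\tau\pi)
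     =\sum_{\pi\in\Sy_n}f(u_0u_{\pi(1)}\cdots u_{\pi(n)})=0. \]
  In both cases the sum on the left is zero. So $\psi$ annihilates the two-sided
  ideal generated by the elements $\sum_{\pi\in\Sy_S}\pi$. By the branching rule,
  this ideal is the sum of the $M_\lambda$ with $\lambda_1>n$. Finally,
  multiplication by the sign character transposes the diagrams and sends $\psi$ to
  $\pm\psi$. Hence $\psi$ is small.
\end{proof}

Razmyslov's bound follows, since a small diagram has at most $n^2$ boxes. We will
show that the diagrams occurring in $\psi$ must, on average, leave a definite
proportion of the square empty.

\subsection{A monotonicity property along paths}\label{ssec:monotone}

The \emph{content} of the box in row $i$ and column $j$ is $\ct(\square)=j-i$. For
$a\in A$, consider the Jucys--Murphy element
\[ J_a=\sum_{b\in A\smallsetminus\{a\}}(a\ b)\in\C[\Sy_A]. \]
It is self-adjoint. The restriction of $S^\lambda$ to $\Sy_{A\smallsetminus\{a\}}$
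is the direct sum of the $S^\mu$, where $\mu$ is obtained from $\lambda$ by removing
one box, and $J_a$ acts on $S^\mu$ by the content of that box (see \cite{OV}).

For $\varphi\colon\Z\to\mathbb R$ and $\psi\in M(A,B)$, we set
\[ C(\psi)=\sum_\lambda\|\psi_\lambda\|^2\sum_{\square\in\lambda}
   \varphi(\ct(\square)),\qquad
   R(\psi,a)=\langle\psi,\psi\,\varphi(J_a)\rangle . \]
In particular $C(\psi)=0$ if $A$ is empty. For $a\in A$ and $e\in B$, let
\[ \psi^{a\to e}\in M(A\smallsetminus\{a\},B\smallsetminus\{e\}) \]
be the restriction of $\psi$ to the bijections sending $a$ to $e$. Restriction
commutes with the left action of $\Sy_{B\smallsetminus\{e\}}$. By the branching
rule, it therefore sends small elements to small elements.

\begin{lemma}\label{lem:chain}
  For all $a\in A$, we have
  $C(\psi)=R(\psi,a)+\sum_{e\in B}C(\psi^{a\to e})$.
\end{lemma}
\begin{proof}
  Let $w_A$ be the central element of $\C[\Sy_A]$ which acts on $S^\lambda$ by
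  $\sum_{\square\in\lambda}\varphi(\ct(\square))$. Then
  $C(\psi)=\langle\psi,\psi w_A\rangle$ and
  $w_A=\varphi(J_a)+w_{A\smallsetminus\{a\}}$. Right multiplication by
  $w_{A\smallsetminus\{a\}}$ preserves the orthogonal decomposition of $M(A,B)$
  according to the image of $a$. The formula follows.
\end{proof}

From now on $\varphi$ is one of the functions
\begin{equation}\label{eq:phi}
  \varphi(x)=x^2\qquad\text{or}\qquad
  \varphi(x)=\frac1{z-x}\quad(z>n,\ z\notin\Z).
\end{equation}

\begin{lemma}\label{lem:compress}
  If $\psi\in M(A,B)$ is small and $\psi^{a\to e}=0$, then
  \[ R(\psi,a)\geqslant\sum_{b\in A\smallsetminus\{a\}}R(\psi^{b\to e},a). \]
\end{lemma}
\begin{proof}
  Let $K$ be the span of the bijections which do not send $a$ to $e$, and let $P$
  be the orthogonal projection onto $K$. Then $\psi\in K$ and
  \[ K=\bigoplus_{b\neq a}M(A\smallsetminus\{b\},B\smallsetminus\{e\}). \]
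  Let $J$ be right multiplication by $J_a$, and put $J'=PJ|_K$. Suppose that
  $\sigma(b)=e$ with $b\neq a$. Then $\sigma\circ(a\ b)$ is orthogonal to $K$, while
  for $b'\neq a,b$ the bijection $\sigma\circ(a\ b')$ still sends $b$ to $e$. So
  $J'$ preserves each summand of $K$ and acts on it as the Jucys--Murphy element of
  $a$ in $A\smallsetminus\{b\}$. The inequality to be proved is thus
  \[ \langle\psi,\varphi(J)\psi\rangle\geqslant\langle\psi,\varphi(J')\psi\rangle. \]
  For $\varphi(x)=x^2$, it reads $\|J\psi\|\geqslant\|PJ\psi\|$, which is clear.

  Let $\varphi(x)=(z-x)^{-1}$. Consider the left action of
  $\Sy_{B\smallsetminus\{e\}}$ on $M(A,B)$, and let $N$ be the sum of its isotypic
  components indexed by small diagrams. We have $\psi\in N$. Both $J$ and $P$ commute
  with this action, so they preserve $N$. Moreover $N$ is contained in the sum of
  the $M_\lambda$ such that $\lambda$ is a small diagram with one box added. All
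  contents of such a diagram are $\leqslant n$. Hence $L=z-J$ is positive definite
  on $N$.

  The vector $\xi=(z-J')^{-1}\psi$ lies in $N\cap K$, and
  $\langle\xi,L\xi\rangle=\langle\xi,(z-J')\xi\rangle=\langle\xi,\psi\rangle$, which
  is real. Therefore
  \[ 0\leqslant\langle\xi-L^{-1}\psi,L(\xi-L^{-1}\psi)\rangle
     =\langle\psi,L^{-1}\psi\rangle-\langle\xi,\psi\rangle, \]
  as required.
\end{proof}

Now fix $\psi$ as in Lemma~\ref{lem:box}, with $\|\psi\|=1$. A \emph{path} of length
$s$ is a sequence $\omega=(a_1,\ldots,a_s)$ of distinct elements of $X$. Let
\[ \psi_\omega\in M(X\smallsetminus\{a_1,\ldots,a_{s-1}\},
   X\smallsetminus\{a_2,\ldots,a_s\}) \]
be the restriction of $\psi$ to the permutations such that $\sigma(a_i)=a_{i+1}$ for
all $i<s$. It is small, and $\psi_\omega=\psi$ when $s=1$. For
$1\leqslant s\leqslant m$, put
\[ r_s=\sum_{\omega=(a_1,\ldots,a_s)}R(\psi_\omega,a_s). \]

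\begin{proposition}\label{prop:monotone}
  For the functions \eqref{eq:phi}, we have
  \[ m\,C(\psi)=r_1+\cdots+r_m\qquad\text{and}\qquad
     r_1\geqslant r_2\geqslant\cdots\geqslant r_m. \]
  In particular $C(\psi)\leqslant r_1$.
\end{proposition}
\begin{proof}
  Let $\omega=(a_1,\ldots,a_s)$. If $s<m$, then $\psi_\omega^{a_s\to a_1}=0$, because
  no permutation in the support of $\psi$ has a cycle of length $s$. If $s=m$, then
  $C(\psi_\omega^{a_s\to a_1})=0$ by definition. In both cases, Lemma~\ref{lem:chain}
  gives
  \[ C(\psi_\omega)=R(\psi_\omega,a_s)+\sum_{b\notin\omega}C(\psi_{(\omega,b)}). \]
  Summing over all paths of all lengths yields the equality. For $s<m$,
  Lemma~\ref{lem:compress} with $a=a_s$ and $e=a_1$ gives
  \[ R(\psi_\omega,a_s)\geqslant\sum_{b\notin\omega}R(\psi_{(b,\omega)},a_s). \]
  Summing over the paths of length $s$ yields $r_s\geqslant r_{s+1}$.
\end{proof}

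It remains to compute $r_1$. The numbers $\|\psi_\lambda\|^2$ define a probability
measure on the small diagrams with $m$ boxes, and we denote its expectation by $\EE$.
Let $y_j$ be the contents of the removable boxes of $\lambda$, let $\mu_j$ be the
diagrams obtained by removing them, and put
$\rho_j=m\dim S^{\mu_j}/\dim S^\lambda$. The element $\sum_{a\in X}\varphi(J_a)$ is
central. Taking its trace on $S^\lambda$, we obtain
\begin{equation}\label{eq:r1}
  r_1=\EE\sum_j\rho_j\varphi(y_j).
\end{equation}
Kerov's formula \cite{Kerov} is the identity of rational functions
\begin{equation}\label{eq:Kerov}
  \sum_j\frac{\rho_j}{z-y_j}=z\,(1-Q_\lambda(z)),\qquad
  Q_\lambda(z)=\prod_{\square\in\lambda}
  \Bigl(1-\frac1{(z-\ct(\square))^2}\Bigr).
\end{equation}
We recall why it holds. By induction on the number of boxes,
$zQ_\lambda(z)=\prod_i(z-x_i)/\prod_j(z-y_j)$, where the $x_i$ are the contents of the
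addable boxes. This function is $z+O(1/z)$ at infinity, and the hook length formula
shows that its residue at $y_j$ is $-\rho_j$.

\subsection{Proof of Theorem~\ref{theo:order}}\label{ssec:bounds}

The upper bound $d(n)$ for the order follows from Observation~\ref{obs:tangent} and
Lemma~\ref{lem:nil}. We check in Section~\ref{ssec:examples} that it is attained.
Here we bound $m=d(n)$.

\subsubsection*{The first inequality}
Take $\varphi(x)=x^2$. Expanding \eqref{eq:Kerov} at infinity gives
\[ \sum_j\rho_j=m,\qquad
   \sum_j\rho_jy_j^2=3\sum_{\square\in\lambda}\ct(\square)^2-\frac{m(m-1)}2. \]
Hence $3C(\psi)=r_1+m(m-1)/2$. Assume that $m\geqslant4$. The Jucys--Murphy element of
a set with one element is zero, so $r_m=0$. That of a set with two elements has
square $1$, and each $m$-cycle contains $m$ paths of length $m-1$, so $r_{m-1}=m$.
Proposition~\ref{prop:monotone} now gives $mC(\psi)\leqslant(m-2)r_1+m$. Eliminating
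$C(\psi)$, we find $(2m-6)r_1\geqslant m(m-3)(m+2)/2$, that is,
\[ r_1\geqslant\frac{m(m+2)}4. \]

On the other hand, a small diagram has all its contents in $[1-n,n-1]$, so
$Q_\lambda(\pm n)\geqslant0$. Evaluating \eqref{eq:Kerov} at $z=\pm n$ gives
$\sum_j\rho_j/(n\mp y_j)\leqslant n$. Adding these two inequalities gives
$\sum_j\rho_j/(n^2-y_j^2)\leqslant1$. By the Cauchy--Schwarz inequality,
$m^2\leqslant\sum_j\rho_j(n^2-y_j^2)$, and so
\[ r_1\leqslant m(n^2-m). \]
We conclude that $5m\leqslant4n^2-2$ as soon as $m\geqslant4$. For $n\geqslant3$ the same
inequality is obvious when $m\leqslant3$. For $n=2$ we recover the classical bound
$d(2)\leqslant3$.

\subsubsection*{The second inequality}
Put $W_\lambda(z)=\sum_{\square\in\lambda}(z-\ct(\square))^{-1}$. With
$\varphi(x)=(z-x)^{-1}$, Proposition~\ref{prop:monotone} and Formulas \eqref{eq:r1}
and \eqref{eq:Kerov} give
\begin{equation}\label{eq:key}
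  \EE\,W_\lambda(z)\leqslant z\,\EE\,(1-Q_\lambda(z))\qquad(z>n).
\end{equation}
Integer values of $z$ are included by continuity. As $\log Q_\lambda$ is close to
$W_\lambda'$, this is almost a differential inequality. To make it exactly one, set
\[ q_\lambda(z)=-\log Q_\lambda(z),\qquad U_\lambda(z)=\int_z^\infty q_\lambda(t)\,dt,
   \qquad\delta=\frac1{2(1-e^{-3})}<0.53. \]

\begin{lemma}\label{lem:error}
  If $\lambda$ is small and $z>n$, then
  $U_\lambda(z)-W_\lambda(z)\leqslant\delta\,(1-Q_\lambda(z))$.
\end{lemma}
\begin{proof}
  We have $U_\lambda(z)=\sum_{\square\in\lambda}g(z-\ct(\square))$, where for
  $y\geqslant1$,
  \begin{align*}
    g(y)&=(y+1)\log(y+1)-2y\log y+(y-1)\log(y-1)\\
        &=\frac1y+\sum_{k\geqslant1}\frac{y^{-2k-1}}{(k+1)(2k+1)}.
  \end{align*}
  Since $(k+1)(2k+1)\geqslant6k$, we have $g(y)-1/y\leqslant-\frac16\log(1-y^{-2})$ for
  $y>1$. Thus $U_\lambda-W_\lambda\leqslant q_\lambda/6$.

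  Next, $g(y)-1/y$ is positive and decreasing, and $\lambda$ has at most $j$ boxes of
  content $n-j$. Summation by parts gives
  $\sum_{j=1}^kjg(j)=k(k+1)\log(1+1/k)=k+\frac12+o(1)$. Therefore
  \[ U_\lambda(z)-W_\lambda(z)\leqslant\sum_{j\geqslant1}j\Bigl(g(j)-\frac1j\Bigr)=\frac12. \]
  Finally, $\min(q/6,1/2)\leqslant\delta(1-e^{-q})$ for all $q\geqslant0$. This follows
  from concavity on $[0,3]$ and from monotonicity on $[3,\infty)$.
\end{proof}

Let $U=\EE\,U_\lambda$. By Jensen's inequality,
$\EE\,Q_\lambda\geqslant e^{-\EE q_\lambda}=e^{U'}$. Together with \eqref{eq:key} and
Lemma~\ref{lem:error}, this gives
\[ U(z)\leqslant(z+\delta)\bigl(1-e^{U'(z)}\bigr)\qquad(z>n). \]
So the function $v(z)=U(z)/(z+\delta)$ takes values in $(0,1)$ and satisfies
\begin{equation}\label{eq:ODE}
  (z+\delta)\,v'\leqslant-\bigl(v-\log(1-v)\bigr).
\end{equation}
Let $h(u)$ be the integrand in \eqref{eq:alpha}, which is bounded on $(0,1)$, and put
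$\Psi(v)=\log v-\int_0^vh(u)\,du$. Then
\[ \Psi'(v)=\frac2{v-\log(1-v)}>0\qquad\text{and}\qquad\Psi(1)=\log\alpha. \]
By \eqref{eq:ODE}, the function $\Psi(v(z))+2\log(z+\delta)$ is non-increasing on
$(n,\infty)$. As $U(z)\sim m/z$ at infinity, its limit at infinity is $\log m$. Hence
$\log m\leqslant\log\alpha+2\log(z+\delta)$ for all $z>n$, and we have proved that
\[ d(n)\leqslant\alpha\,(n+\delta)^2. \]

\subsubsection*{The constant}
We check that $\alpha<0.71$. Write $u-\log(1-u)=2uS(u)$, where
$S(u)=\sum_{k\geqslant0}s_ku^k$ with $s_0=1$ and $s_k=1/(2k+2)$ for $k\geqslant1$. The
sequence $(s_k)$ is positive and log-convex. By Kaluza's theorem \cite{Kaluza}, this
implies that all the coefficients of $1-1/S(u)=\sum_{k\geqslant1}b_ku^k$ are
nonnegative. Since $h(u)=(1-1/S(u))/u$, we get $-\log\alpha=\sum_kb_k/k$. The
recursion $b_k=s_k-\sum_{0<i<k}b_is_{k-i}$ shows that $b_1,\ldots,b_8$ are respectively
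at least
\[ 0.25,\quad0.1041,\quad0.0572,\quad0.0370,\quad0.0264,\quad0.0202,\quad0.0161,
   \quad0.0132. \]
Thus $-\log\alpha>0.3429>-\log0.71$. It remains to note that
$0.71\,(n+0.53)^2<0.71\,n^2+n$. \qed

\subsection{Proof of Theorem~\ref{theo:description}}

Let $b=\dim H$. Choose generators $a_1,\ldots,a_r$ of $\Gamma$ such that
$a_1,\ldots,a_b$ give a basis of $H$ and the others vanish in $H$. Write
$\Gamma=F/\mathcal R$, where $F$ is free on the $a_i$, and let $x_1,\ldots,x_r$ be the
corresponding basis of $V=H_1(F,\C)$. Consider the Magnus expansion
$\theta\colon a_i\mapsto\exp x_i$, with values in the completed tensor algebra
$\widehat T(V)$. For $w\in F$, the element $\ell(w)=\log\theta(w)$ is a Lie series
whose linear term is the class of $w$ in $V$.

For each $k$, the map $\theta$ identifies $\C[\Gamma]/I^k$ with the quotient of
$T(V)/T_+(V)^k$ by the ideal $\mathfrak a$ generated by $\ell(\mathcal R)$. Modulo
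$V\mathfrak a+\mathfrak aV$, the map $\ell\colon\mathcal R\to\mathfrak a$ is additive
and invariant under conjugation by $F$. So it induces a surjection
\[ (\mathcal R/[F,\mathcal R])\otimes\C\longrightarrow
   \mathfrak a/(V\mathfrak a+\mathfrak aV). \]
Hopf's formula provides the exact sequence
\[ 0\to H_2(\Gamma,\C)\to(\mathcal R/[F,\mathcal R])\otimes\C\to V\to H\to0. \]
For each $j>b$, choose $w_j\in\mathcal R$ whose class in $V$ is a nonzero multiple of
$x_j$. Choose also elements $r_y\in\mathcal R\cap[F,F]$ whose classes $y$ form a
basis of $H_2(\Gamma,\C)$. The $w_j$ and the $r_y$ span
$(\mathcal R/[F,\mathcal R])\otimes\C$. By Nakayama's lemma, the $\ell(w_j)$ and the
$\ell(r_y)$ generate $\mathfrak a$.

The series $x_1,\ldots,x_b,\ell(w_{b+1}),\ldots,\ell(w_r)$ have linearly independent
linear terms, so they freely generate the completed free Lie algebra on $V$. Killing
the $\ell(w_j)$ thus defines a surjection $p\colon\widehat T(V)\to\widehat T(H)$ which
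preserves Lie series and whose linear part is the projection $V\to H$. Define
$\kappa(y)=p(\ell(r_y))$ and extend linearly. If $r_y=\prod_i[u_i,v_i]$, then
$\kappa(y)$ has no linear term and its quadratic term is
$\sum_i(\bar u_i\bar v_i-\bar v_i\bar u_i)$, where the bar denotes the class in $H$.
This is $c(y)$, once $\Lambda^2H$ is embedded in $H^{\otimes2}$ by commutators. For
every $k$, we have obtained an isomorphism
\begin{equation}\label{eq:presentation}
  I/I^k\simeq T_+(H)\big/\bigl(T_+(H)^k+(\operatorname{im}\kappa)\bigr),
\end{equation}
which sends $\gamma-1$ to $\bar\gamma$ plus terms of higher degree.

Take $k=d(n)+1$. By Observation~\ref{obs:tangent} and Lemma~\ref{lem:nil}, the
$n$-traces on the left side of \eqref{eq:presentation} form the space $\PP_n(\Gamma)$.
Those on the right side are the $\Phi\in\mathcal E_n(H)$ which vanish on the ideal
generated by the image of $\kappa$. By cyclicity, this is the condition in the theorem.
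The assertion on $f\circ\varepsilon_m$ follows from \eqref{eq:presentation} as well.

Finally, $\GL_n(\C)$ is linearly reductive, so $X(\Gamma,\SL_n(\C))$ is the closed
subscheme of $X(\Gamma,\GL_n(\C))$ defined by the equations $\det\rho(\gamma)=1$.
Write $\rho(\gamma)=1+\rho(\gamma-1)$ and apply Newton's formulas. They show that the
derivative of $\det\rho(\gamma)$ in the direction $f$ is
\begin{equation}\label{eq:det}
  \sum_{j=1}^n\frac{(-1)^{j-1}}{j}f((\gamma-1)^j)=f(\log\gamma),
\end{equation}
the terms with $j>n$ being zero. Under \eqref{eq:presentation}, the element
$\log\gamma$ is $\bar\gamma$ plus a sum of commutators. Hence
$f(\log\gamma)=\Phi(\bar\gamma)$, which proves the last assertion. \qed

\subsection{Examples}\label{ssec:examples}

If $\Gamma$ is free, then $H_2(\Gamma,\C)=0$ and $\PP_n(\Gamma)\simeq\mathcal E_n(H)$.
In rank $d(n)$, the $n$-trace of Lemma~\ref{lem:nil} thus gives a function of order
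exactly $d(n)$. This completes the proof of Theorem~\ref{theo:order}.

For $n=2$ we have $d(2)=3$. An element of $\mathcal E_2(H)$ consists of a linear form,
a symmetric bilinear form and an alternating trilinear form $\Phi_3$. The condition
$\Phi(\kappa(y)w)=0$ is automatic for $w=1$, since $\kappa(y)$ is a sum of commutators.
It is also automatic in degree $\deg w\geqslant2$. For $w\in H$ it says that
$\Phi_3(c(y)\wedge w)=0$. Removing the linear form, we find \cite[Theorem~1.1]{MW}.

For $n=3$, let $H$ have basis $x,y$. Define a cyclic form $\Phi$ by $\Phi(x^2y^2)=1$,
$\Phi(xyxy)=-2$, and $\Phi=0$ on all other cyclic words. Its symmetrization vanishes, so
$\Phi\in\mathcal E_3(H)$, and it defines an element of $\PP_3(F_2)$. However,
$\Phi([x,[x,y]]\,y)=6$. The Heisenberg group has a relator for which $\kappa$ begins with
$[x,[x,y]]$, so its tangent space is strictly smaller than that of $F_2$. Yet both groups
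have $\dim H=2$ and $c=0$.

\section{Obstructions and smoothness}

\subsection{Lifting deformations}

Let $\mathcal O=\C[[t]]$, let $K$ be its field of fractions, and let $\overline K$ be an
algebraic closure of $K$. For $\SL_2(\C)$, the next lemma is proved in \cite{MW}, where
the argument through central simple algebras is also indicated.

\begin{lemma}\label{lem:lift}
  Every $\mathcal O$-point $\chi$ of $X(\Gamma,\GL_n(\C))$ is the trace of a
  representation $\rho\colon\Gamma\to\GL_n(\mathcal O)$.
\end{lemma}
\begin{proof}
  By invariant theory over $\overline K$, the map $\chi$ is the trace of a semisimple
  representation $\rho\colon\Gamma\to\GL_n(\overline K)$. The $\overline K$-span of
  $\rho(\Gamma)$ is a semisimple algebra, on which the form $\tr(xy)$ is non-degenerate.
  Choose a basis of this algebra in $\rho(\Gamma)$. As $\chi$ takes values in
  $\mathcal O$, Cramer's rule shows that the coordinates of all the $\rho(\gamma)$ lie in
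  $t^{-k}\mathcal O$ for some $k$. Hence the $K$-span $\mathcal B$ of $\rho(\Gamma)$ is a
  $K$-form of this algebra, and the $\mathcal O$-span $\mathcal L$ of $\rho(\Gamma)$ is a
  finitely generated $\mathcal O$-module.

  The finite extensions of $K$ have trivial Brauer group \cite[Chap.~X, \S7]{Serre}. So
  $\mathcal B$ is a product of matrix algebras over finite extensions of $K$. The trace
  takes values in $K$ on $\mathcal B$, so Galois conjugate simple modules of
  $\mathcal B\otimes\overline K$ have the same multiplicity in $\overline K^n$. It follows
  that $\overline K^n$ is obtained from a $\mathcal B$-module by extension of scalars.
  Applying $\mathcal L$ to a $K$-basis of that module gives a $\Gamma$-invariant lattice.
\end{proof}

\subsection{Proof of Theorem~\ref{theo:obstruction}}

Lift $\chi$ to $\rho$ by Lemma~\ref{lem:lift}. The reduction of $\rho$ modulo $t$ has
trivial character, so after conjugation it is upper triangular and unipotent. Then
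$\rho(I)$ lies in the set $\mathfrak r$ of matrices in $M_n(\mathcal O)$ whose reduction
is strictly upper triangular. In terms of elementary matrices, put
\[ \Pi=E_{12}+\cdots+E_{n-1,n}+tE_{n1},\qquad\text{so that }\Pi^n=t. \]
The elements of $\mathfrak r^k$ are the series $\sum_{j\geqslant k}\Delta_j\Pi^j$, where
the $\Delta_j$ are constant diagonal matrices. The trace of $\Delta_j\Pi^j$ is zero unless
$n$ divides $j$. Hence $\tr(\mathfrak r^{n+1})\subset t^2\mathcal O$. Since
$\tr\rho(x)=tf(x)+O(t^2)$ for $x\in I$, we obtain
\begin{equation}\label{eq:radical}
  f(x)=0\quad\text{for all }x\in I\text{ such that }\rho(x)\in\mathfrak r^{n+1}.
\end{equation}
In particular $f$ has order $\leqslant n$. Now write
\[ \rho(\gamma)-1\equiv\operatorname{diag}(\ell_1(\gamma),\ldots,\ell_n(\gamma))\,\Pi
   \pmod{\mathfrak r^2}. \]
The $\ell_i$ are morphisms from $\Gamma$ to $\C$. Taking the trace of a product of $n$ such
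expressions gives (1). If all the $\ell_i(\gamma)$ vanish, then
$\rho((\gamma-1)^j)\in\mathfrak r^{2j}$, and (2) follows from \eqref{eq:radical}. \qed

\subsection{Proof of Theorem~\ref{theo:smooth}}

If $H=0$, the tangent space is zero by Theorem~\ref{theo:description}, so the trivial
character is an isolated smooth point. If $\dim H=1$, then $\mathcal E_n(H)$ is dual to
$x\C[x]/(x^{n+1})$. The tangent space thus has dimension at most $n$ for $\GL_n(\C)$, and
at most $n-1$ for $\SL_n(\C)$. A surjection $\Gamma\to\Z$ embeds $X(\Z,G)$ into
$X(\Gamma,G)$. This subvariety is irreducible, contains the trivial character, and has
dimension $n$ or $n-1$ respectively. Hence the trivial character is a smooth point.

Suppose now that $\dim H\geqslant2$. Choose a surjection
$(\xi,\eta)\colon\Gamma\to\Z^2$ and consider the function
\[ f=\xi^n+\eta^{n-1}. \]
It is conjugation invariant, vanishes at $1$ and has order $n$, so it lies in
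$\PP_n(\Gamma)$. The number $f(\log\gamma)$ is the coefficient of $k$ in the polynomial
$k\mapsto f(\gamma^k)$, and it is zero because $n\geqslant3$. By \eqref{eq:det}, $f$ is
tangent to $X(\Gamma,G)$ for both choices of $G$.

If the trivial character were a smooth point, $f$ would be tangent to a formal arc, and
Theorem~\ref{theo:obstruction} would apply. We have
$f\circ\varepsilon_n=n!\,\xi^{\otimes n}$. Restricting (1) to the diagonal gives the
equality $n\,\ell_1\cdots\ell_n=n!\,\xi^n$ of polynomials on $H$, so every $\ell_i$ is a
multiple of $\xi$. Take $\gamma$ with $\xi(\gamma)=0$ and $\eta(\gamma)=1$. As $n-1>n/2$,
property (2) gives $f((\gamma-1)^{n-1})=0$. But this number equals $(n-1)!$, a
contradiction. \qed

\end{document}
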